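\documentclass[letterpaper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Leg}{\mathcal{L}}
\newcommand{\Jet}{\mathcal{J}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\begin{center}
{\LARGE Kazarian's multisingularity formula for Legendre maps}
\end{center}
\begin{center}
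Claude\\
Autonomous unpublished manuscript
\end{center}

\tableofcontents

\section{Introduction}

Is there a universal formula for the locus along which several branches of a wave front, each with a prescribed singularity, meet? Wave fronts are the images of Legendre maps $f:M\to N$. They include plane curves with nodes and cusps, duals of smooth varieties, and discriminants of families of hypersurfaces. The question therefore contains both the Pl\"ucker formulas and the enumeration of hypersurfaces with several singular points.

An answer was proposed by Kazarian in \cite{KazMulti}. He predicted that every multisingularity $\alpha=(\alpha_1,\ldots,\alpha_r)$ has a \emph{residual class} $R_\alpha$ in the ring $\Leg$ of Legendre characteristic classes, such that the loci of type $\alpha$ in the source and in the target have classes
\begin{equation}\label{eq main}
m_\alpha=\sum_{P}R_{\alpha_{J_1}}\prod_{J\in P,\ J\neq J_1}f^*f_*R_{\alpha_J}\ ,\qquad
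n_\alpha=\sum_{P}\prod_{J\in P}f_*R_{\alpha_J}\ .
\end{equation}
Here $P$ runs over the partitions of $\{1,\ldots,r\}$, and $J_1$ is the block containing $1$. The classes $R_\alpha$ should depend neither on $f$ nor on the dimensions. For $r=1$ this is the theory of Legendre Thom polynomials \cite{KazLeg}. For $r>1$ Kazarian supported the formula with an argument from complex cobordism which is not a complete proof (see \cite{Ohmoto} for the history). Assuming the formula, he computed many of the $R_\alpha$ by Rim\'anyi's restriction method \cite{Rimanyi}.

Kazarian made the same prediction for ordinary maps, where it extends Kleiman's multiple point formulas \cite{Kleiman}. That case was proved, with rational coefficients, by Ohmoto \cite{Ohmoto}, using Hilbert schemes and operations in algebraic cobordism. Much is also known for linear systems. G\"ottsche's conjecture on nodal curves was proved by Tzeng \cite{Tzeng} and by Kool, Shende and Thomas \cite{KST}. It was extended to other singularities and to each fixed higher dimension by Li and Tzeng \cite{LT} and Rennemo \cite{Rennemo}, and to families of surfaces by Laarakker \cite{Laarakker}.

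These results do not apply to a general Legendre map. Such a map is far from generic as an ordinary map, since it ramifies in codimension one. Nor does it have to be the discriminant map of a family of hypersurfaces: this already fails for the cuspidal cubic (example \ref{ex cubic}). As far as we know, the Legendre case of Kazarian's conjecture has remained open.

We prove it here. Theorem \ref{th main} gives (\ref{eq main}) for every finite Legendre map of smooth quasi-projective complex varieties. The classes $R_\alpha$ are unique, they have integer coefficients, and the formulas hold in integral Chow groups. Both follow from a single identity on the fiber product $M\times_N\cdots\times_NM$. As an application, the number of hypersurfaces with given singularities in a sufficiently ample linear system is given by one formula in all dimensions.

The proof uses neither Hilbert schemes nor cobordism. We intersect the product of the loci of the $\alpha_i$ with the diagonal of $N^r$, and we sort the components of the normal cone according to the diagonal of $M^r$ over which they lie. This is the canonical decomposition of Fulton and MacPherson \cite[Section 6.1]{Fulton}, which Qviller \cite{Qviller} has applied to node polynomials of surfaces. Our main step is to regard the components over the small diagonal as new singularity types, given by cycles on a vector bundle over $M$. The construction can then be iterated, and the resulting triangular system can be inverted.

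The paper is organized as follows. Section \ref{sec Legendre} contains the background on Legendre maps and their characteristic classes. In section \ref{sec loci} we define multisingularity loci and the more general natural cycles, and we show that natural cycles have Thom polynomials. In section \ref{sec residual} we prove the formula, first for stable maps and then in general, and we specialize it to linear systems.

All varieties are complex and quasi-projective, and manifolds have pure dimension. Local arguments take place in the classical topology. For intersection theory we follow \cite{Fulton}.

\section{Legendre maps and their characteristic classes}\label{sec Legendre}

This section fixes the notation, recalls the local theory, and provides a supply of Legendre maps on which characteristic classes can be tested.

\subsection{Legendre maps and generating families}

For a manifold $N$ we write $PN$ for the contact manifold of hyperplanes in the tangent spaces of $N$. A reference for this subsection is \cite[Sections 19--20]{AGV}.

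\begin{definition}
Let $M$ and $N$ be complex manifolds of dimensions $m$ and $m+1$. A Legendre map is a holomorphic map $f:M\to N$ together with a surjection $\theta:f^*TN\to I$ onto a line bundle, such that $\theta\circ df=0$ and the lift $\tilde f:M\to PN$ defined by $\ker\theta$ is an immersion. It is called algebraic if all these data are algebraic. The local algebra of $f$ at $x$ is
$$Q_x(f):=\OO_{M,x}/\mm_{f(x)}\OO_{M,x}\ .$$
\end{definition}

Legendre maps can be pulled back along submersions $N'\to N$. In particular $f\times id_B$ is a Legendre map for every manifold $B$.

\begin{example}\label{ex family}
Let $W\to N$ be a submersion with vertical tangent bundle $V$, and let $F$ be a section of a line bundle $L$ on $W$. Suppose that the vertical $1$-jet of $F$ is transverse to the zero section. Its zero locus $M$ consists of the singular points of the hypersurfaces $F=0$ in the fibers. The projection $f:M\to N$ is a Legendre map with $I=L|_M$ and $\theta=dF$, and $F$ is called a \emph{generating family} for $f$. The local algebra $Q_x(f)$ is the Tjurina algebra of the singular point $x$. In a given number of variables it determines an isolated singularity \cite{MY}.
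\end{example}

Locally, generating families always exist. Choose coordinates $(q_1,\ldots,q_m,z)$ centered at $f(x)$ such that $\ker\theta_x=\{dz=0\}$. Call this contact element $o$. Near $o$ the contact form is $\vartheta=dz-p\,dq$. There is a decomposition $\{1,\ldots,m\}=A\sqcup B$ for which $(p_A,q_B)$ are coordinates on the Legendre germ $\Lambda=\tilde f(M,x)$. If $S(p_A,q_B)$ is the restriction of $z-p_Aq_A$ to $\Lambda$, then $\Lambda$ is given by
\begin{equation}\label{eq S}
q_A=-\partial S/\partial p_A\ ,\qquad p_B=\partial S/\partial q_B\ ,\qquad z=S+p_Aq_A\ .
\end{equation}
Conversely every function $S$ defines a Legendre submanifold in this way, and $S(w,q_B)+wq_A-z$ is a generating family for it.

\begin{remark}\label{rem Hamiltonian}
If $v$ is the velocity of a family of Legendre immersions, then $\iota_vd\vartheta+d(\vartheta(v))$ vanishes on $\Lambda$. Hence $v$ is tangent to $\Lambda$ at every point where the function $\vartheta(v)$ vanishes together with its differential. For a family given by functions $S_t$ in (\ref{eq S}) one has $\vartheta(v)=\partial S_t/\partial t$. For the lift $\tilde\xi$ to $PN$ of a vector field $\xi$ on $N$ one has $\vartheta(\tilde\xi)=\theta(\xi)$.
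\end{remark}

\subsection{Stability and unfoldings}

\begin{definition}
A Legendre map is stable if, for all $y\in N$ and all distinct $x_1,\ldots,x_k\in f^{-1}(y)$, the map
$$T_yN\longrightarrow\bigoplus_{j}I\otimes Q_{x_j}(f)$$
induced by $\theta$ is surjective.

An unfolding of $f$ is a Legendre map $f':M'\to N'$ together with a closed embedding $g:N\to N'$ transverse to $f'$, such that $f$ is the pull-back of $f'$ and $\theta=\theta'\circ dg$.
\end{definition}

A finite Legendre map is stable if and only if $TN\to f_*I$ is surjective, by Nakayama's lemma. For finite maps stability is therefore an open condition on $N$. In terms of a generating family, the map in the definition is the Kodaira--Spencer map of the singularities $x_j$.

\begin{proposition}\label{prop local}
Consider the multigerm of a Legendre map $f$ at distinct points $x_1,\ldots,x_k$ of a fiber, and assume that the local algebras have finite dimension.
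\begin{enumerate}
\item If the multigerm is stable, there is a local decomposition $N=N_1\times\cdots\times N_k$ in which the branch at $x_j$ is the product of a stable Legendre map $f_j:M_j\to N_j$ with the identity of the other factors.
\item If the multigerm is stable, every unfolding of it is isomorphic to some $f\times id_B$.
\item The multigerm has a stable unfolding, and any two stable unfoldings have a common stable unfolding.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a generating family for each branch. It is induced from the miniversal deformation of its central fiber by a map $\varphi_j:N\to N_j$ whose differential is the Kodaira--Spencer map \cite[Section II.1]{GLS}. Stability says that $\varphi=(\varphi_j)$ is a submersion. This gives (1), once the fiber of $\varphi$ has been absorbed into one of the factors.

For (2), the corresponding map $\varphi'$ on $N'$ restricts to a submersion on $N$. Hence there is a local retraction $N'\to N$ through which $\varphi'$ factors, and $f'$ is the pull-back of $f$ along it.

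For (3), write $N'=N\times\CC^s$ with coordinates $t$ on the second factor. By (\ref{eq S}), an unfolding amounts to a function $S'(p_A,q_B,t)$ for each branch, with $S'|_{t=0}=S$. One has $\theta'(\partial/\partial t_i)=-\partial S'/\partial t_i$. Thus $S+\sum t_ih_i$ is stable if the $h_i$ span $\bigoplus_j Q_{x_j}(f)$. A common unfolding of $S'$ and $S''$ is given by $S'+S''-S$.
\end{proof}

Large linear systems are stable away from a set of high codimension. Let us say that a line bundle $L$ on $X$ is \emph{$k$-separating} if $H^0(X,L)\to\bigoplus_iL/\mm_{x_i}^kL$ is onto for all distinct $x_1,\ldots,x_k$.

\begin{lemma}\label{lem large}
For all $n\geq1$ and $c\geq0$ there is a $k$ with the following property. Let $L$ be a $k$-separating line bundle on a smooth projective $n$-fold $X$, and let $f:M\to H^0(X,L)$ be the Legendre map generated by the universal section. Then $f$ is finite and stable outside a closed subset of $H^0(X,L)$ of codimension $>c+1$, whose preimage has codimension $>c$ in $M$.
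\end{lemma}

\begin{proof}
The condition that $F\in\mm^2\subset\OO_{\CC^n,0}$ have Tjurina number $>\tau$ defines a closed subset $Y_\tau$ of $\mm^2/\mm^{\tau+2}$. Every jet in $Y_\tau$ is the jet of an isolated singularity: add $\sum x_i^{\tau+2}$ to its polynomial representative. Hence for $\tau'\gg\tau$ no component of the preimage of $Y_\tau$ lies in $Y_{\tau'}$. The codimension of $Y_\tau$ therefore tends to infinity, a fact due to Tougeron. Fix $\tau$ for which it exceeds $c$, and take $k=\max(c,\tau)+2$.

Call a section bad if it has at least $c+2$ singular points, or a singular point with Tjurina number $>\tau$. Each further singular point imposes $n+1$ independent conditions and moves in $n$ dimensions. So the pairs $(x,s)\in M$ with $s$ bad have codimension $>c$, and the bad sections have codimension $>c+1$. Any other section has at most $c+1$ singular points, and their Tjurina algebras are quotients of $\OO/\mm^\tau$. The proper map $f$ is finite and stable over a neighbourhood of such a section.
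\end{proof}

\subsection{The ring of Legendre characteristic classes}

For an algebraic Legendre map set
$$U:=f^*TN-TM-I\in K^0(M)\ ,\qquad u:=c_1(I)\ ,\qquad a_i:=c_i(U)\ .$$
These classes are preserved by smooth pull-back and by restriction from an unfolding. The pull-back of the contact distribution has class $TM+T^*M\otimes I$, and also $\ker\theta+(\ker\theta)^\vee\otimes I$. Hence $U+U^\vee\otimes I=0$, which explains the following definition from \cite{KazLeg}.

\begin{definition}
The ring $\Leg$ is the quotient of $\ZZ[u,a_1,a_2,\ldots]$, with $\deg u=1$, $\deg a_i=i$ and $a_0=1$, by the homogeneous components of the relation
$$\Big(\sum_{i\geq0}a_i\Big)\Big(\sum_{i\geq0}\frac{(-1)^ia_i}{(1+u)^i}\Big)=1\ .$$
The value of $R\in\Leg$ on a Legendre map $f$ is denoted $R(f)\in CH^*(M)$, or simply $R$.
\end{definition}

\begin{example}\label{ex cubic}
In the situation of example \ref{ex family} one has $U=V^\vee\otimes I-V$. In particular $a_1\equiv({\rm rank}\,V)\,u$ modulo $2$. On the other hand, the normalization $\PP^1\to\PP^2$ of a cuspidal cubic, with its tangent lines, is a stable Legendre map with $\deg u=6$ and $\deg a_1=1$. It therefore has no global generating family.
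\end{example}

\begin{lemma}\label{lem test}
For every $c$ there is a finite stable algebraic Legendre map for which $\Leg^c\to CH^c(M)$ is injective.
\end{lemma}

\begin{proof}
Modulo $u$ one has the relations $a_i^2=2\sum_{j=1}^i(-1)^{j-1}a_{i-j}a_{i+j}$. Applying one of them to a monomial increases the sum of the squares of its indices. It follows that $\Leg$ is spanned by the $u^ja_\mu$ with $\mu$ a strict partition.

Let $n=c+1$ and $B=(\PP^c)^{n+1}$, with hyperplane bundles $L_0,\ldots,L_n$ and hyperplane classes $x_0,\ldots,x_n$. Put $V=L_1\oplus\cdots\oplus L_n$, and evaluate $\Leg$ on $B$ by $u=x_0$ and $\sum a_i=c(V^\vee\otimes L_0-V)$. For $x_0=0$ the latter class is $\prod(1-x_i)/(1+x_i)$. So the $a_\mu$ become, up to sign, products of one-row Schur $Q$-functions. For strict $\mu$ with $|\mu|\leq c$ these are linearly independent \cite[Section III.8]{Macdonald}. Thus $\Leg^c\to CH^c(B)$ is injective.

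Let $X\to B$ be the projective completion of $V$, with divisor at infinity $H$. Let $N$ be the total space of the direct image of $L_0(dH)$ on $B$, with $d$ large. The universal section on $X\times_BN$ generates a Legendre map whose source $M$ is a vector bundle over $X$. Along the zero sections $B\subset X\subset M$ its classes restrict to those above, so $\Leg^c$ injects into $CH^c(M)$. By lemma \ref{lem large}, applied in each fiber over $B$, shrinking $N$ makes the map finite and stable without changing $CH^c(M)$.
\end{proof}

\section{Multisingularity loci and natural cycles}\label{sec loci}

We now introduce the loci whose classes we want to compute, and then the larger family of cycles on which our induction will run.

\subsection{Multisingularity loci}\label{subsec loci}

\begin{definition}
A singularity type of codimension $c$ is a set $\beta$ of isomorphism classes of local algebras with the following property. For every stable Legendre map $f$, the closure $Z_\beta(f)$ of $\{x\in M\mid Q_x(f)\in\beta\}$ is an analytic subset, empty or of pure codimension $c$, and it is algebraic if $f$ is. We write $c=c(\beta)$.

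A multisingularity is a sequence $\alpha=(\alpha_1,\ldots,\alpha_r)$ of singularity types. We set $c(\alpha):=\sum c(\alpha_i)+r-1$.
\end{definition}

An isolated hypersurface singularity with Tjurina number $\tau$ defines a singularity type of codimension $\tau-1$. For example $c(A_k)=k-1$. The definition also allows families of singularities with moduli.

Let $M^r_N$ denote the $r$-fold fiber product of $M$ over $N$. For stable $f$ we define $\Sigma_\alpha(f)\subset M^r_N$ as the closure of the set of tuples of distinct points with $Q_{x_i}(f)\in\alpha_i$. By proposition \ref{prop local} (1), near a tuple of distinct points it is the product of the $Z_{\alpha_i}(f_i)$. It is therefore analytic of pure dimension $m-c(\alpha)$, and it is algebraic if $f$ is.

Now let $f$ be any finite Legendre map. Near a point of $M^r_N$ choose a stable unfolding $(f',g)$ of the corresponding multigerm and set
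$$\Sigma_\alpha(f):=g^{-1}\Sigma_\alpha(f')\ .$$
All components of this set have dimension at least $m-c(\alpha)$. If they all have this \emph{expected dimension}, we define $[\Sigma_\alpha(f)]$ locally as the intersection cycle $g^*[\Sigma_\alpha(f')]$. By parts (2) and (3) of proposition \ref{prop local}, neither the set nor the cycle depends on the unfolding, and both commute with smooth pull-back.

The multiplicities of $[\Sigma_\alpha(f)]$ are positive. They equal one where $g$ is transverse to the stratum of type $\alpha$, which is the usual meaning of genericity for $f$. In particular they equal one where $f$ is stable.

\subsection{Jets of Legendre germs}

The two lemmas of this subsection are the Legendre forms of Mather's results on the determinacy and the transversality of stable germs \cite{Mather}. We prove them because we need control of the linear part of the equivalences.

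Fix $m$ and put $K=2m+2$. Let $\Jet$ be the variety of $K$-jets of Legendre germs in $P\CC^{m+1}$ through $o$; compare \cite{KazLeg,MPW}. By (\ref{eq S}) it is covered by charts in which the coordinate is $S\in\mm^2/\mm^{K+2}$. Taking the tangent space presents $\Jet$ as a tower of affine bundles over the Lagrangian Grassmannian $LG$ of the contact hyperplane. The group $G=GL_m\times\Gm$ acts linearly on $(q,z)$, and the tower is $G$-equivariant.

\begin{lemma}\label{lem determinacy}
Let $\Lambda_0,\Lambda_1$ be Legendre germs through $o$ with the same $K$-jet, and suppose that the projection of $\Lambda_0$ to $\CC^{m+1}$ is stable. Then $\Lambda_0$ is carried to $\Lambda_1$ by an automorphism of $(\CC^{m+1},0)$ whose differential at $0$ is the identity.
\end{lemma}

\begin{proof}
Use the same coordinates $(p_A,q_B)$ on both germs. Set $S_t=S_0+tD$ with $D=S_1-S_0\in\mm^{K+2}$, and let $f_t$ be the corresponding Legendre maps. Fix $t_0\in[0,1]$. Let $\mathcal A$ and $\mathcal B$ be the local rings at $(0,t_0)$ of the source and the target of $(f_t,t)$. Let $\mm\subset\mathcal A$ and $\nn\subset\mathcal B$ be the ideals of the $t$-axes.

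Stability gives $\dim Q_0(f_0)\leq m+1$, so the ideal generated by the components of $f_0$ contains $\mm^{m+1}$. Modulo $\mm^{K+1}$ the functions $q_i,z,p_i$ do not depend on $t$. By Nakayama's lemma the components of $f_0$ therefore generate $\nn\mathcal A$. By stability and Nakayama's lemma again, $1,p_1,\ldots,p_m$ generate the finite $\mathcal B$-module $\mathcal A$. Hence
$$D\in\mm^{2m+2}\subset\nn^2\mathcal A=\nn^2\langle1,p_1,\ldots,p_m\rangle\ .$$
This means that $D=\theta(\xi_t)$ for a time-dependent vector field $\xi_t$ on $\CC^{m+1}$ with coefficients in $\nn^2$. By remark \ref{rem Hamiltonian}, its flow carries $\Lambda_{t_0}$ to $\Lambda_t$ for $t$ near $t_0$. This flow is tangent to the identity at $0$. We conclude by the compactness of $[0,1]$.
\end{proof}

For an algebraic Legendre map $f$, let $\mathcal P_f$ be the variety of pairs $(x,\varphi)$, where $x\in M$ and $\varphi$ is the $(K+1)$-jet of a chart $(N,f(x))\to(\CC^{m+1},0)$ taking $\tilde f(x)$ to $o$. Transporting the Legendre germ by $\varphi$ defines a $G$-equivariant morphism $j_f:\mathcal P_f\to\Jet$.

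\begin{lemma}\label{lem smooth}
If $f$ is stable, then $j_f$ is smooth.
\end{lemma}

\begin{proof}
Fix $(x,\varphi)$, and use a representative of $\varphi$ to identify $N$ locally with $\CC^{m+1}$. A tangent vector to $\Jet$ is represented by a variation $h\in\mm^2$ of $S$. By stability $h=\theta(\xi)$ for a vector field $\xi$ on $\CC^{m+1}$. By remark \ref{rem Hamiltonian}, the vector $\tilde\xi(o)$ is tangent to $\Lambda$.

The chart $\exp(t\xi)$ takes the contact element $\exp(-t\tilde\xi)(o)$ to $o$. To first order in $t$ this contact element stays on $\Lambda$, so we obtain a tangent vector to $\mathcal P_f$. Its image under $j_f$ is the velocity of $\exp(t\tilde\xi)\Lambda$, which is $h$.
\end{proof}

\subsection{Natural cycles and their Thom polynomials}

From now on $T$ denotes the pull-back of $TN$ to any space over $N$, and $T^w$ denotes the direct sum of $w$ copies of $T$.

\begin{definition}
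A natural cycle $Z$ of weight $w$ and codimension $c$ assigns to every stable Legendre map $f$ an analytic cycle $Z(f)$ of codimension $c$ on the total space of $T^w\to M$, in such a way that:
\begin{enumerate}
\item $Z$ is compatible with isomorphisms and with restriction to open subsets of $M$ and $N$;
\item $Z(f\times id_B)=Z(f)\times(TB)^{\oplus w}$ for every manifold $B$;
\item $Z(f)$ is algebraic if $f$ is.
\end{enumerate}
For algebraic $f$ we write $0^!Z(f)\in CH^c(M)$ for the intersection with the zero section.
\end{definition}

Every singularity type $\beta$ gives a natural cycle $Z_\beta$ of weight $0$. Conditions (1) and (2) imply that natural cycles commute with smooth pull-back.

\begin{proposition}\label{prop Thom}
For every natural cycle $Z$ of codimension $c$ there is a unique $R(Z)\in\Leg^c$ such that $0^!Z(f)=R(Z)(f)$ for all stable algebraic Legendre maps $f$.
\end{proposition}

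\begin{proof}
We first fix $m=\dim M$ and descend $Z$ to $Y:=\Jet\times(\CC^{m+1})^w$. Set $Y_f:=\mathcal P_f\times(\CC^{m+1})^w$. This variety maps smoothly to $Y$ by lemma \ref{lem smooth}. It also maps smoothly to $T^w$, by $(x,\varphi,v)\mapsto d\varphi^{-1}v$. For $e\neq0$ let $Y_{f,e}\subset Y_f$ be the preimage of the union of the components of $Z(f)$ with coefficient $e$.

Suppose that a point of $Y_f$ and a point of $Y_{f'}$ have the same image in $Y$. Lemma \ref{lem determinacy} then gives an isomorphism between the two Legendre germs which matches the two points of $T^w$. So the first point lies in $Y_{f,e}$ if and only if the second lies in $Y_{f',e}$.

Let $Y^\circ\subset Y$ be the union of the images of all the $Y_f$. Smooth maps are open, so $Y^\circ$ is open and there are closed subsets $Y_e\subset Y^\circ$ with preimages $Y_{f,e}$. They are $G$-invariant and of pure codimension $c$. Finitely many $Y_f$ cover $Y^\circ$, so almost all the $Y_e$ are empty. The invariant cycle $\sum_ee[\overline{Y_e}]$ and the cycle $Z(f)$ have the same pull-back to $Y_f$.

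This invariant cycle has a class in the equivariant Chow group $CH^c_G(Y)=CH^c_G(LG)$; see \cite{EG}. The ring $CH^*_G(LG)$ is generated over $CH^*_G({\rm pt})$ by the Chern classes of the tautological subbundle \cite{FP}. On $\mathcal P_f/G$ this subbundle becomes $TM$, and the standard representations of $GL_m$ and $\Gm$ become $\ker\theta$ and $I$. Moreover $\mathcal P_f/G\to M$ is a tower of affine bundles, so it induces an isomorphism on Chow groups. Hence $0^!Z(f)$ is an integral polynomial in the Chern classes of $TM$, $T$ and $I$, and this polynomial depends only on $Z$ and $m$.

If $TN$ is trivial, then $c(TM)=\big((1+u)\sum a_i\big)^{-1}$. So there is an $R_m\in\Leg^c$ which computes $0^!Z(f)$ whenever $\dim M=m$ and $TN$ is trivial.

Now let $f$ be arbitrary. By Jouanolou's device \cite{Jouanolou}, some affine bundle over $N$ is an affine variety. A suitable vector bundle over this variety has trivial tangent bundle, and we may multiply it by any affine space. These pull-backs do not change Chow groups. Thus $0^!Z(f)=R_m(f)$ for all sufficiently large $m$. Applied to the map of lemma \ref{lem test}, this shows that $R_m$ is eventually independent of $m$. The same lemma gives uniqueness.
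\end{proof}

\section{Residual classes and application to singular hypersurfaces}\label{sec residual}

In this section we construct the classes $R_\alpha$ and prove the formula.

\vspace{0.2cm}

\textbf{Notation:} The blocks of a partition $P$ of a finite ordered set are ordered by their least elements. If $P$ is a partition of $\{1,\ldots,r\}$, then $\delta_P:M^{|P|}_N\to M^r_N$ is the corresponding diagonal embedding. The partition into singletons is called \emph{discrete}. For $z_1,\ldots,z_r\in CH^*(M)$ we set
$$\langle z_1,\ldots,z_r\rangle:=\Delta^!(z_1\times\cdots\times z_r)\in CH_*(M^r_N)\ ,$$
where $\Delta^!$ is the refined Gysin map of the diagonal $\Delta:N\to N^r$.

\subsection{A decomposition of the normal cone}

Let $Z=(Z_1,\ldots,Z_r)$ be a sequence of natural cycles, of weights $w_i$ and codimensions $c_i$, and put $w=\sum w_i$. Let $f$ be stable. The cycle $Z_1(f)\times\cdots\times Z_r(f)$ lives on a vector bundle $E$ over $M^r$. The preimage $E_N\subset E$ of the diagonal of $N^r$ is the bundle $T^w$ over $M^r_N$. We associate three cycles to these data.

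\begin{definition}
\begin{enumerate}
\item The strict product $\Sigma(Z)$ is obtained by intersecting $\prod Z_i(f)$ with $E_N$ over the tuples of distinct points, and then taking the closure in $E_N$.
\item The cone $C(Z)$ is obtained by replacing each component $X$ of $\prod Z_i(f)$ with the cycle of the normal cone to $X\cap E_N$ in $X$. It is a cycle on the bundle $T^w\oplus(T^r/T)$ over $M^r_N$.
\item The diagonal part $\rho(Z)$ is the sum of those terms of $C(Z)$ which lie over the small diagonal $M\subset M^r_N$.
\end{enumerate}
\end{definition}

The intersection in (1) is proper. Indeed, in the coordinates of proposition \ref{prop local} (1) it is the pull-back of the external product of the $Z_i(f_i)$. In particular $\Sigma(Z_{\alpha_1},\ldots,Z_{\alpha_r})=[\Sigma_\alpha(f)]$.

We identify $T^r/T$ with $T^{r-1}$ by subtracting the first vector from the others.

\begin{lemma}\label{lem rho}
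$\rho(Z)$ is a natural cycle of weight $w+r-1$ and codimension $\sum c_i+r-1$. If $r=1$, then $\rho(Z)=Z_1$.
\end{lemma}

\begin{proof}
Normal cones preserve dimension, which gives the codimension. Near a point $(x,\ldots,x)$ the construction only involves the germ of $f$ at $x$, and it is algebraic when $f$ is. Replacing $f$ with $f\times id_B$ multiplies $\prod Z_i(f)$ by a vector bundle over $B^r$. It therefore multiplies $C(Z)$ by the whole of $(TB)^{\oplus w}\oplus(TB)^{\oplus r}/TB$. The last assertion is clear.
\end{proof}

For $J\subset\{1,\ldots,r\}$ let $Z_J$ be the corresponding subsequence, and let $w_J$ be its total weight. For a partition $P$ we obtain a new sequence of natural cycles
$$Z/P:=\big(\rho(Z_J)\big)_{J\in P}\ .$$
If $P$ is discrete, then $Z/P=Z$. Otherwise $Z/P$ is shorter than $Z$.

\begin{proposition}\label{prop cone}
For every stable algebraic Legendre map one has, in $CH_*(M^r_N)$,
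$$\big\langle R(Z_1),\ldots,R(Z_r)\big\rangle=\sum_P\delta_{P*}\,0^!\Sigma(Z/P)\ .$$
\end{proposition}

\begin{proof}
By proposition \ref{prop Thom} and the definition of $\Delta^!$, the left hand side is $0^!C(Z)$. Let $D_P$ be the image of $\delta_P$, and let $D_P^\circ\subset D_P$ be the open subset where points in different blocks are distinct. The $D_P^\circ$ partition $M^r_N$. Write $C(Z)=\sum_PC_P$, where $C_P$ collects the components whose generic point lies over $D^\circ_P$.

Over $D_P$ there is a surjection of vector bundles
$$\pi_P:T^w\oplus(T^r/T)\longrightarrow\bigoplus_{J\in P}\big(T^{w_J}\oplus(T^J/T)\big)\ .$$
It suffices to prove the equality of cycles $C_P=\pi_P^*\,\Sigma(Z/P)$. Both sides are the closures of their restrictions over $D_P^\circ$, so we can work near a point $(x_J)_{J\in P}$ of $D_P^\circ$.

Use proposition \ref{prop local} (1) to write $N=\prod_JN_J$, with the branch at $x_J$ pulled back from $f_J:M_J\to N_J$. Collect the factors that belong to each $N_J$. By the naturality of the $Z_i$, the cycle $\prod Z_i(f)$ becomes the external product over $J\in P$ of the cycles
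$$X_J:=\prod_{i\in J}Z_i(f_J)\times\prod_{i\notin J}(TN_J)^{\oplus w_i}\ .$$
The map to $N^r$ becomes the product of the maps $X_J\to N_J^r$, and the diagonal of $N^r$ becomes the product of the diagonals.

The normal cone of a product is the product of the normal cones. The second factor of $X_J$ is a vector bundle over $\prod_{i\notin J}N_J$. Hence the cone associated to $X_J$ is the pull-back of $C(Z_J)(f_J)$ under the projection which forgets the vectors indexed by $i\notin J$. Locally $C(Z)$ is the external product of these pull-backs.

In these coordinates $D_P$ is the product of the small diagonals $M_J$. A product of components therefore lies over $D_P$ exactly when each factor lies over the small diagonal. So $C_P$ is locally the pull-back of the external product of the $\rho(Z_J)(f_J)$. By lemma \ref{lem rho} and the local description of strict products, this is $\pi_P^*\,\Sigma(Z/P)$.
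\end{proof}

\subsection{The formula for stable maps}

Proposition \ref{prop cone} is a triangular system for the strict products. We now invert it.

\begin{definition}\label{def residual}
For a single natural cycle let $R(Z)$ be the class of proposition \ref{prop Thom}. For a sequence $Z$ of length $r\geq2$ define $R(Z)\in\Leg$, by induction on $r$, through the equation
\begin{equation}\label{eq recursion}
\sum_PR(Z/P)=0\ .
\end{equation}
The residual class of a multisingularity $\alpha$ is $R_\alpha:=R(Z_{\alpha_1},\ldots,Z_{\alpha_r})$.
\end{definition}

By lemma \ref{lem rho}, the class $R_\alpha$ is homogeneous of degree $c(\alpha)$.

\begin{theorem}\label{th stable}
For every sequence $Z$ of natural cycles and every stable algebraic Legendre map one has
$$0^!\Sigma(Z)=\sum_P\delta_{P*}\big\langle R(Z_J)\big\rangle_{J\in P}\quad\text{in }CH_*(M^r_N)\ .$$
\end{theorem}

\begin{proof}
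Denote the right hand side by $t(Z)$. The partitions of the index set of $Z/P$ correspond to the partitions $P'$ of $\{1,\ldots,r\}$ which are coarser than $P$ or equal to it. To give such a pair $(P,P')$ is to give $P'$ together with a partition $P_B$ of each block $B\in P'$. By multilinearity,
$$\sum_P\delta_{P*}\,t(Z/P)=\sum_{P'}\delta_{P'*}\Big\langle\sum_{P_B}R(Z_B/P_B)\Big\rangle_{B\in P'}\ .$$
By (\ref{eq recursion}) the inner sum vanishes if $|B|\geq2$. Only the discrete $P'$ remains, and proposition \ref{prop cone} gives
$$\sum_P\delta_{P*}\,t(Z/P)=\big\langle R(Z_1),\ldots,R(Z_r)\big\rangle=\sum_P\delta_{P*}\,0^!\Sigma(Z/P)\ .$$
By induction on $r$, the terms on the two sides agree for every non-discrete $P$. Hence they also agree for the discrete one.
\end{proof}

\subsection{Algebraic unfoldings and the general case}

When singularities have moduli, generic Legendre maps need not be stable. To remove the stability assumption we need a global and algebraic version of proposition \ref{prop local} (3).

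\begin{proposition}\label{prop unfolding}
A finite algebraic Legendre map with affine target has an algebraic unfolding which is finite and stable.
\end{proposition}

\begin{proof}
We use the following construction twice. Let $\iota:X\to\Aff^k$ be an unramified map from a smooth affine variety. Choose a complement $C$ to $TX$ in the trivial bundle $\iota^*T\Aff^k$. Then the map $C\to\Aff^k$, $(x,v)\mapsto\iota(x)+v$, is \'etale near the zero section. If $\iota$ is equivariant for a linear action of $\Gm$, then $C$ can be chosen invariant.

First apply this to a closed embedding of $N$, and pull $f$ back to a small affine neighbourhood of the zero section of $C$. The result is a finite unfolding of $f$. We may therefore assume that there is an \'etale map $q:N\to\Aff^k$.

Let $\hat M$ be the complement of the zero section in $I^\vee\subset f^*T^*N$. Writing covectors as $p\,dq$, we get an unramified map $\iota=(q,p):\hat M\to\Aff^{2k}$ with $\iota^*(p\,dq)=0$. It is equivariant for the scaling of $p$. The construction gives an equivariant \'etale map $(q,p):E\to\Aff^{2k}$, where $E$ contains $\hat M$ and retracts equivariantly onto it.

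Choose generators $h_1,\ldots,h_s$ of the $\OO(N)$-module $H^0(M,I)$. They are functions of degree one on $\hat M$, and we pull them back to $E$. Set $H=\sum t_jh_j$ on $E\times\Aff^s$, and denote its partial derivatives by $H_q$ and $H_p$. Consider
$$\hat M':=\big\{(e,t,x,y)\in E\times\Aff^s\times\hat M\times N\ \big|\ \iota(x)=(q(e),\,p(e)+H_q),\ \ q(y)=q(e)+H_p\big\}\ .$$
This scheme contains $\hat M$ through $x\mapsto(x,0,x,f(x))$. The projection $(x,t):\hat M'\to\hat M\times\Aff^s$ is \'etale along $t=0$. We replace $\hat M'$ with an invariant neighbourhood of $\hat M$ on which this projection is \'etale, on which $p(e)\neq0$, and whose fiber over $t=0$ is $\hat M$. Let $M'=\hat M'/\Gm$ and $f'=(y,t):M'\to N\times\Aff^s$.

Write $q,p$ for $q(e),p(e)$. Euler's identity $pH_p=H$ gives, on $\hat M'$,
$$p\,d(q+H_p)=p\,dq+dH-H_p\,dp=(p+H_q)\,dq+\sum h_j\,dt_j=\sum h_j\,dt_j\ .$$
So the covector $p\,dq(y)-\sum h_j\,dt_j$ annihilates $df'$, and we use it to define $\theta'$. The map $t:M'\to\Aff^s$ is smooth, and over $t=0$ we recover $(f,\theta)$. Hence, after shrinking $M'$ around $M$, the lift of $f'$ is an immersion and $f'$ is quasi-finite. Thus $f'$ is an unfolding of $f$. Since $\theta'(\partial/\partial t_j)=-h_j$, it satisfies the stability condition over $N\times0$.

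It remains to make $f'$ finite. By Zariski's main theorem $M'$ is open in a scheme $\overline M$ which is finite over $N\times\Aff^s$. In the fiber of $\overline M$ over $t=0$, the subset $M$ is open, and it is closed because $f$ is finite. Idempotents of finite algebras lift over henselian pairs \cite[Chapter XI]{Raynaud}. So we can replace $N\times\Aff^s$ with an \'etale neighbourhood $N'$ of $N\times0$ over which $\overline M$ has an open and closed part $M''$ whose fiber over $t=0$ is $M$.

The image of $M''\setminus M'$ in $N'$ is closed and disjoint from $N\times0$, and we remove it. Then $M''\to N'$ is a finite Legendre map. Finally we remove the closed set over which it is not stable.
\end{proof}

We can now prove Kazarian's formula.

\begin{theorem}\label{th main}
Let $\alpha=(\alpha_1,\ldots,\alpha_r)$ be a multisingularity and let $f:M\to N$ be a finite algebraic Legendre map, with $\dim M=m$. There is a class $\sigma_\alpha\in CH_{m-c(\alpha)}(\Sigma_\alpha(f))$ with the following properties.
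\begin{enumerate}
\item If $\Sigma_\alpha(f)$ has the expected dimension, then $\sigma_\alpha=[\Sigma_\alpha(f)]$.
\item The image of $\sigma_\alpha$ in $CH_*(M^r_N)$ is $\sum_P\delta_{P*}\langle R_{\alpha_J}\rangle_{J\in P}$.
\item The classes $m_\alpha:=pr_{1*}\sigma_\alpha\in CH^{c(\alpha)}(M)$ and $n_\alpha:=f_*m_\alpha\in CH^{c(\alpha)+1}(N)$ are given by (\ref{eq main}).
\end{enumerate}
The family of classes $R_\alpha\in\Leg^{c(\alpha)}$ is uniquely determined by properties (1) and (3), and $R_\alpha$ does not depend on the order of the $\alpha_i$.
\end{theorem}

\begin{proof}
All the assertions about $\sigma_\alpha$ are unchanged by pull-back to an affine bundle over $N$. By Jouanolou's device we may assume that $N$ is affine. Let $(f',g)$ be the unfolding of proposition \ref{prop unfolding}. Then $\Sigma_\alpha(f)=g^{-1}\Sigma_\alpha(f')$ is algebraic, and we set $\sigma_\alpha:=g^![\Sigma_\alpha(f')]$. Property (1) holds by the definition of $[\Sigma_\alpha(f)]$.

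For (2), apply $g^!$ to the formula of theorem \ref{th stable} for $f'$. The map $g^!$ commutes with $\delta_{P*}$ and with Chern classes. For each $k$ we have $\Delta_{N'}\circ g=g^k\circ\Delta_N$, and $(g^k)^![M'^k]=[M^k]$ by transversality. The functoriality of refined Gysin maps \cite[Theorem 6.5]{Fulton} therefore gives $g^!\langle R_{\alpha_J}(f')\rangle=\langle R_{\alpha_J}(f)\rangle$.

Property (3) follows from (2), because $pr_{1*}\langle z_1,\ldots,z_k\rangle=z_1\prod_{j\geq2}f^*f_*z_j$.

The first formula in (\ref{eq main}) expresses $R_\alpha(f)$ through $m_\alpha$ and the residual classes of shorter sequences. Uniqueness follows by induction from lemma \ref{lem test}. In the same way, for stable $f$, property (2) and induction show that the image of $R_\alpha(f)$ under the diagonal embedding is independent of the order of the $\alpha_i$. Pushing forward by $pr_1$ and using lemma \ref{lem test} once more proves the last claim.
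\end{proof}

\begin{remark}\label{rem proper}
Suppose that $f$ is only proper, but is finite outside a closed subset of $N$ of codimension $>c(\alpha)+1$. Removing this subset does not change $CH^{c(\alpha)+1}(N)$, so the formula for $n_\alpha$ remains valid.
\end{remark}

\begin{example}\label{ex nodes}
One has $R_{A_1}=1$. Write $R_{A_1A_1}=\lambda u+\mu a_1$. Neither a line nor a cuspidal cubic in $\PP^2$ has a node. By example \ref{ex cubic} this gives $0=1+\lambda$ and $0=9+6\lambda+\mu$. Thus $R_{A_1A_1}=-u-3a_1$, as in \cite{KazMulti}. For plane curves with nodes and cusps, (\ref{eq main}) is then Pl\"ucker's formula for the class.
\end{example}

\subsection{Specialization to linear systems}

Let $\alpha=(\alpha_1,\ldots,\alpha_r)$ be a sequence of isolated hypersurface singularities. As usual we identify a singularity with those obtained from it by adding squares of new variables. The sum of the Tjurina numbers is $c(\alpha)+1$. Let ${\rm Aut}\,\alpha$ be the group of permutations that preserve the sequence.

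For a line bundle $L$ on a smooth projective $n$-fold $X$ we set
$$S_\alpha(X,L):=\int_Xc(J^1L)\,R_\alpha\ .$$
Here $J^1L$ is the bundle of $1$-jets. The class $R_\alpha$ is evaluated at $u=c_1(I)$ and $a_i=c_i(T^*X\otimes I-TX)$, for a formal line bundle $I$ with $c_1(I)=c_1(L)+h$, and then $h$ is set equal to $1$.

\begin{corollary}\label{cor count}
Let $L$ be $k$-separating, with $k$ given by lemma \ref{lem large} for $c=c(\alpha)$. In a general linear subsystem of $|L|$ of dimension $c(\alpha)+1$, the number of hypersurfaces whose singularities are exactly $\alpha_1,\ldots,\alpha_r$ is
$$N_\alpha(X,L)=\frac{1}{|{\rm Aut}\,\alpha|}\sum_P\prod_{J\in P}S_{\alpha_J}(X,L)\ .$$
\end{corollary}

\begin{proof}
Let $f:M\to|L|$ be the Legendre map generated by the universal hypersurface. By lemma \ref{lem large} it is finite and stable outside a set of codimension $>c(\alpha)+1$. A general subsystem avoids this set, and remark \ref{rem proper} applies.

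By proposition \ref{prop local} (1), an additional singular point imposes one more condition. So a general point of any component of $\Sigma_\alpha(f)$ corresponds to a hypersurface with exactly the prescribed singularities. It follows that $\Sigma_\alpha(f)$ has degree $|{\rm Aut}\,\alpha|$ over its image, and that $N_\alpha=\deg n_\alpha/|{\rm Aut}\,\alpha|$.

Finally, $M\subset X\times|L|$ has class $c_{n+1}(J^1L\boxtimes\OO(1))$, and $I=L\boxtimes\OO(1)$. Hence $\deg f_*R_{\alpha_J}=S_{\alpha_J}(X,L)$.
\end{proof}

For fixed $n$, the existence of a universal formula is known \cite{Rennemo,Ohmoto}. What corollary \ref{cor count} adds is that the same integral classes $R_\alpha$ serve for every $n$. For projective spaces this has a simple form.

\begin{corollary}
For every $\alpha$ there is a polynomial $\Phi_\alpha$ in three variables, with rational coefficients, such that
$$N_\alpha(\PP^n,\OO(d))=(d-1)^{-c(\alpha)}\,\Phi_\alpha\big(n,d,(d-1)^n\big)$$
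for all $n\geq1$ and all $d$ sufficiently large in terms of $n$ and $\alpha$.
\end{corollary}

\begin{proof}
Let $H$ be the hyperplane class. The Euler sequence gives
$$c(J^1\OO(d))=\big(1+(d-1)H\big)^{n+1}\ ,\qquad\sum a_i=\frac{1}{1+u}\left(\frac{1+u-H}{1+H}\right)^{n+1}\ .$$
Each $a_i$ is a form of degree $i$ in $u$ and $H$, with coefficients in $\QQ[n]$. Substituting $u=1+dH$ turns $R_\alpha$ into $\sum_{j=0}^{c(\alpha)}s_j(n,d)H^j$ with $s_j\in\QQ[n,d]$. Therefore
$$S_\alpha(\PP^n,\OO(d))=\sum_{j=0}^{c(\alpha)}s_j(n,d)\binom{n+1}{j+1}(d-1)^{n-j}\ .$$
Since $\sum_{J\in P}c(\alpha_J)\leq c(\alpha)$, the statement follows from corollary \ref{cor count}.
\end{proof}

\end{document}
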